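\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{\bf Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\cL}{\mathcal L}

\begin{document}

\title[Singular free boundaries in the $p$-obstacle problem]{Singular Lipschitz free boundaries in the obstacle problem for the $p$-Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider nonnegative solutions of $\Delta_pu=\chi_{\{u>0\}}$. For $p=2$, a theorem of Caffarelli states that the free boundary is smooth wherever the contact set has positive density. We prove that this is false for every $1<p<2$, in every dimension $n\ge4$. For $1<p<3/2$ and $n\ge5$ we show that even a Lipschitz free boundary can be singular: there is a solution whose contact set is a convex circular cone.

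We also prove, for every $1<p<\infty$, that Lipschitz free boundaries are $C^{1,\alpha}$ if the Lipschitz constant is small or if $n=2$.
\end{abstract}

\maketitle

\section{Introduction and main results}

In this paper we deal with the free boundary in the obstacle problem for the $p$-Laplacian. For $1<p<\infty$ we write
$$\Delta_pu:=\operatorname{div}(|\nabla u|^{p-2}\nabla u),$$
and we consider the problem
\begin{equation}\label{ob}
u\ge0,\qquad \Delta_pu=\chi_{\{u>0\}}\quad\text{in }\Omega,
\end{equation}
where $\Omega\subset\R^n$ is a domain. We call $K(u):=\{u=0\}$ the \emph{contact set} and $F(u):=\partial\{u>0\}\cap\Omega$ the \emph{free boundary}.

Problem \eqref{ob} arises when one minimizes
$$J(w)=\int_\Omega\Big(\frac{|\nabla w|^p}{p}+w\Big)dx$$
among nonnegative functions. By strict convexity, every solution is locally the only minimizer with its own boundary values.

For $p=2$, Caffarelli \cite{C1,C2} proved that $F(u)$ is smooth near every point where $K(u)$ has positive density. In particular, Lipschitz free boundaries are smooth. His proof rests on the convexity of entire solutions.

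For $p\ne2$ the operator is singular or degenerate along the whole free boundary, because $\nabla u$ vanishes there. The optimal growth of $u$ and the porosity of $F(u)$ were obtained in \cite{KKPS}. Estimates for the $(n-1)$-dimensional measure of $F(u)$ were proved in \cite{LS} for $p>2$, and in \cite{CLRT} for more general operators. To our knowledge, it has remained open whether Caffarelli's theorem holds for \eqref{ob} when $p\neq 2$, and even whether Lipschitz free boundaries are $C^1$. Corners were found in \cite{FKR} for a different problem, at a critical point of a nonconstant obstacle. Those examples do not solve \eqref{ob}.

For problems of Bernoulli type, Lipschitz free boundaries are known to be $C^{1,\alpha}$. This is due to Caffarelli \cite{C3} for the Laplacian, to Lewis and Nystr\"om \cite{LN} for the $p$-Laplacian, and to Ferrari and Lederman \cite{FL} for the $p(x)$-Laplacian with right hand side. See \cite{DR,FJL} for recent developments.

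Our starting point is the strategy of \cite{FL}. One blows up the solution, determines its behavior at points where the free boundary can be touched by a ball, classifies the limit by a Liouville theorem, and concludes with a flatness theorem. We apply it to
$$v=(qu)^{1/q},\qquad q=\frac p{p-1},$$
which solves a one-phase problem with $|\nabla v|=1$ on smooth parts of $F(u)$. We find conditions under which the strategy succeeds, and we show that in general its Liouville step is false. This answers both questions above in the negative.

\smallskip

We state our main results next, writing $x=(x',x_n)$.

\begin{thm}[Positive density does not imply regularity]\label{double}
Let $n\ge4$ and $1<p<2$. There exist $L>0$ and a solution $u$ to \eqref{ob} in $\R^n$, homogeneous of degree $q$, such that
$$K(u)=\{|x_n|\ge L|x'|\}.$$
\end{thm}

\begin{thm}[Lipschitz does not imply $C^1$]\label{single}
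Let $n\ge5$ and $1<p<3/2$, or let $n=4$ and $5/4<p<3/2$. There exist $L>0$ and a solution $u$ to \eqref{ob} in $\R^n$, homogeneous of degree $q$, such that
$$K(u)=\{x_n\le-L|x'|\}.$$
\end{thm}

\begin{thm}[Regularity]\label{reg}
Let $1<p<\infty$, and let $u$ be a solution to \eqref{ob} in $B_1$ with $0\in F(u)$. Then $F(u)$ is a $C^{1,\alpha}$ graph near $0$ in each of the following cases:
\begin{itemize}
\item[(a)] $u=0$ in $B_r\cap\{x_n\le-\delta_0r\}$ for some $0<r\le1$. This holds if $F(u)$ is a Lipschitz graph with constant at most $\delta_0$.
\item[(b)] $n=2$ and $F(u)$ is a Lipschitz graph near $0$.
\item[(c)] For some $\delta>0$ and $0<r\le\kappa$, we have $|K(u)\cap B_r|\ge\delta|B_r|$ and $|p-2|\le\kappa$.
\end{itemize}
\end{thm}

The constants $\alpha,\delta_0>0$ are universal (see Subsection \ref{assump}), and $\kappa>0$ depends only on $n$ and $\delta$. Theorems \ref{double} and \ref{single} show that the smallness conditions in (c) and (a) cannot be dropped. We do not decide whether Caffarelli's theorem holds for $p>2$ or for $n\le3$ (see Remark \ref{open}).

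The thresholds $p=2$ and $p=3/2$ correspond to $q=2$ and $q=3$. They come from the cylindrical solution $c|x'|^q$. Axially symmetric solutions of degree $q$ that are close to it must cross it at least $\min\{q,n-1\}$ times. We follow these crossings along a family of solutions of an ordinary differential equation. The number of upward crossings can change only when a free boundary is created.

Shooting with a count of zeros is a classical method. Thin contact cones next to a cylindrical solution were found by Savin and Yu \cite{SY} for the semilinear Alt--Phillips equation with exponent close to $1$, and this is the closest construction we know of. The gradient bound in Lemma \ref{modica} is of the type introduced in \cite{M,CGS}. The flatness result, Theorem \ref{flat}, adapts the method of De Silva \cite{D} and De Silva and Savin \cite{DS}. We include its proof because we need constants that are uniform in $p$.

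The plan of the paper is the following. Section \ref{prelim} contains the basic estimates. In Section \ref{liouv} we obtain Liouville type results, and in Section \ref{regul} we prove Theorem \ref{reg}. Section \ref{ode} is devoted to the equation of axially symmetric homogeneous solutions, and Section \ref{sing} to the proofs of Theorems \ref{double} and \ref{single}. We collect some consequences in Section \ref{conseq}. Appendix \ref{app} contains an estimate for the linearized problem.

\subsection{Assumptions}\label{assump}
We always take $n\ge2$ and $1<p_{\min}\le p\le p_{\max}<\infty$. A constant is called \emph{universal} if it depends only on $n$, $p_{\min}$ and $p_{\max}$. When we say that $F(u)$ is a Lipschitz graph, we mean that locally $\{u>0\}=\{x_n>g(x')\}$ in suitable coordinates, with $g$ Lipschitz.

\section{Basic definitions, notation and preliminaries}\label{prelim}

In this section we fix the notation and gather the standard tools.

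\medskip
\noindent{\bf Notation.} We write $B_r^+=B_r\cap\{x_n>0\}$ and $t_+=\max\{t,0\}$. Given a solution $u$, we always set $v=(qu)^{1/q}$, and similarly when there are subscripts.

\begin{defn}
A \emph{solution} to \eqref{ob} is a nonnegative $u\in W^{1,p}_{\rm loc}(\Omega)\cap C(\Omega)$ that satisfies the equation in the weak sense. It is \emph{entire} if $\Omega=\R^n$. It is a \emph{half-space solution} if $v=(x\cdot e)_+$ for a unit vector $e$.
\end{defn}

The rescalings $u_r(x)=r^{-q}u(rx)$ are again solutions, and $v_r(x)=v(rx)/r$.

We use two classical estimates for continuous weak solutions $u\ge0$ of $\Delta_pu=f$ in $B_4$, with $|f|\le1$. The first is Harnack's inequality, $\sup_{B_1}u\le C(u(0)+1)$ \cite{Se,T}. The second bounds the $C^{1,\beta}(B_{1/2})$ norm of $u$ in terms of $\sup_{B_1}u$ \cite{DB,To}. For the uniformity of the constants in $p\in[p_{\min},p_{\max}]$, see \cite{Wo,Fa}. We also recall that a solution to \eqref{ob} is real analytic where $u>0$ and $\nabla u\neq0$.

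For $\psi\in C^2$ with $\nabla\psi\ne0$ we define
$$E[\psi]:=|\nabla\psi|^p+\psi\,\Delta_p\psi .$$
If $w=\psi_+^q/q$, then $|\nabla w|^{p-2}\nabla w=\psi_+|\nabla\psi|^{p-2}\nabla\psi$. Therefore $\Delta_pw=E[\psi]\chi_{\{\psi>0\}}$ in the weak sense. In particular, $E[v]=1$ where $u>0$ and $\nabla u\ne0$.

\begin{lem}\label{comp}
Let $u$ be a solution in $\Omega$, let $D\Subset\Omega$ be open, and let $\psi\in C^2(\overline D)$ with $\nabla\psi\neq0$.
\begin{itemize}
\item[(i)] If $E[\psi]\le1$ in $D\cap\{\psi>0\}$ and $v\le\psi_+$ on $\partial D$, then $v\le\psi_+$ in $D$.
\item[(ii)] If $E[\psi]\ge1$ in $D\cap\{\psi>0\}$ and $\psi\le v$ on $\partial D$, then $\psi\le v$ in $D$.
\end{itemize}
\end{lem}

\begin{proof}
Let $w=\psi_+^q/q$. In case (i), $\Delta_pu=1\ge\Delta_pw$ on $\{u>w\}$, and we test with $(u-w)_+$. In case (ii), $\Delta_pw\ge1\ge\Delta_pu$ on $\{w>u\}$, and we test with $(w-u)_+$.
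\end{proof}

The same argument with $w=n^{1-q}|x-x_0|^q/q$ gives the lower bound below. Harnack's inequality gives the upper bound (compare \cite{KKPS}). Namely, if $B_{4r}(x_0)\subset\Omega$, then
\begin{equation}\label{growth}
\begin{aligned}
\max_{\partial B_r(x_0)}v&\ge n^{-1/p}\,r&&\text{if }x_0\in\overline{\{u>0\}},\\
\sup_{B_r(x_0)}v&\le Cr&&\text{if }u(x_0)=0.
\end{aligned}
\end{equation}

\begin{lem}\label{cpt}
Let $u_j$ be solutions in $B_{R_j}$ with exponents $p_j\to p$. Assume that $R_j\to\infty$ and that $u_j(0)$ is bounded. Then a subsequence converges in $C^1_{\rm loc}(\R^n)$ to an entire solution $u$ with exponent $p$. If $x_j\in F(u_j)$ and $x_j\to x$, then $x\in F(u)$.
\end{lem}

\begin{proof}
The convergence follows from the two classical estimates. The limit satisfies \eqref{growth}, and the last assertion follows from the lower bound there. Moreover $\Delta_pu=f$, where $f$ is a weak-$*$ limit of $\chi_{\{u_j>0\}}$. Clearly $f=1$ in $\{u>0\}$. The lower bound in \eqref{growth}, applied to $u_j$, gives $f=0$ in the interior of $K(u)$. Finally, \eqref{growth} shows that $F(u)$ is porous, so it has measure zero.
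\end{proof}

If $0\in F(u)$, we call \emph{blow-up} of $u$ any limit of $u_{r_j}$ with $r_j\to0$. By a diagonal argument, a blow-up of a blow-up of $u$ is a blow-up of $u$.

\section{Liouville type results}\label{liouv}

In this section we classify the entire solutions that vanish on one side of a flat piece of the free boundary. We begin with a sharp gradient bound.

\begin{lem}\label{modica}
If $u$ is an entire solution, then $|\nabla v|\le1$ in $\{u>0\}$. Consequently $v(x)\le\operatorname{dist}(x,K(u))$.
\end{lem}

\begin{proof}
We rescale around a point $x$ by the factor $v(x)>0$. The classical estimates then show that $\Lambda:=\sup_{\{u>0\}}|\nabla v|$ is finite. Suppose that $\Lambda>1$. We rescale in the same way along a maximizing sequence and apply Lemma \ref{cpt}. We may thus assume that $v(0)=1$ and $|\nabla v(0)|=\Lambda$.

Near $0$ the function $v$ is smooth, and $E[v]=1$ reads
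$$a_{ij}(\nabla v)v_{ij}=\frac{|\nabla v|^{2-p}-|\nabla v|^2}{v},\qquad a_{ij}(\xi)=\delta_{ij}+(p-2)\frac{\xi_i\xi_j}{|\xi|^2}.$$
At $0$ we have $D^2v\,\nabla v=0$. Differentiating the equation in the direction $\nabla v(0)$, we get $a_{ij}v_kv_{ijk}=\Lambda^2(\Lambda^2-\Lambda^{2-p})>0$ at $0$. Hence
$$\tfrac12a_{ij}\partial_{ij}|\nabla v|^2=a_{ij}v_kv_{ijk}+a_{ij}v_{ki}v_{kj}>0$$
at a maximum point of $|\nabla v|^2$, a contradiction.
\end{proof}

The next lemma describes a solution near a free boundary point that is regular from one side. It plays the role of the asymptotic developments in \cite{FL}.

\begin{lem}\label{touch}
Let $u$ be a solution with $0\in F(u)$. Let $\psi_0$ be smooth, with $\psi_0(0)=0$ and $\nabla\psi_0(0)\ne0$. Assume that, near $0$, we have $v\le(\psi_0)_+$, and $E[\psi_0]\le1$ in $\{\psi_0\ge0\}$. Then $v=(\psi_0)_+$ near $0$.
\end{lem}

\begin{proof}
Take $r$ so small that the assumptions hold in $B_r$, $\nabla\psi_0\neq0$ in $B_r$, and $D=B_r\cap\{\psi_0>0\}$ is connected. If $v=\psi_0$ at a point of $D$, then $\nabla v=\nabla\psi_0\ne0$ there. The equation is then uniformly elliptic nearby, and the strong maximum principle applies. So either $v\equiv\psi_0$ in $D$, or $v<\psi_0$ in $D$. We exclude the second case.

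For $0<\varrho<r$ and $0<\eps<1/2$, let
$$\psi=\psi_0+\eps h,\qquad h=|x|^2-\varrho^2/2-\psi_0 .$$
In $B_\varrho$ both $h$ and $\psi_0$ are $O(\varrho)$, and $\nabla h=-\nabla\psi_0(0)+O(\varrho)$. Hence
$$E[\psi]=E[\psi_0]-\eps\big(p|\nabla\psi_0(0)|^p+O(\varrho)\big)+O(\eps^2).$$
Where $\psi>0$ we have $\psi_0>-\eps\varrho^2$, and so $E[\psi_0]\le1+C\eps\varrho^2$. We fix $\varrho$ so small that $E[\psi]<1$ in $B_\varrho\cap\{\psi>0\}$ for all small $\eps$.

On $\partial B_\varrho\cap\{\psi_0\le\varrho^2/2\}$ we have $\psi\ge\psi_0$. On the compact set $\partial B_\varrho\cap\{\psi_0\ge\varrho^2/2\}$ the difference $\psi_0-v$ has a positive minimum. Thus $v\le\psi_+$ on $\partial B_\varrho$ for small $\eps$, and Lemma \ref{comp} gives $v\le\psi_+$ in $B_\varrho$. Since $\psi(0)<0$, the solution vanishes near $0$. This contradicts $0\in F(u)$.
\end{proof}

\begin{prop}\label{half}
Let $u$ be an entire solution, $x_0\in F(u)$ and $|e|=1$. If $u$ vanishes in $B_r(x_0)\cap\{(x-x_0)\cdot e\le0\}$ for some $r>0$, then
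$$v=(x-x_0)\cdot e\quad\text{in }\{(x-x_0)\cdot e>0\}.$$
In particular, if $0\in F(u)$ and $u=0$ in $\{x_n\le0\}$, then $v=(x_n)_+$.
\end{prop}

\begin{proof}
Let $\psi_0=(x-x_0)\cdot e$. By Lemma \ref{modica}, $v\le(\psi_0)_+$ near $x_0$. By Lemma \ref{touch}, equality holds there. Let $O$ be the interior of $\{v=\psi_0>0\}$. At a boundary point of $O$ in $\{\psi_0>0\}$ we have $v>0$ and $\nabla v=e$, so $v$ is analytic nearby. Such a point belongs to $O$. Hence $O=\{\psi_0>0\}$.
\end{proof}

\begin{prop}\label{plane}
Let $n=2$, and let $g:\R\to\R$ be Lipschitz with $g(0)=0$. Let $u$ be an entire solution that vanishes in $\{x_2\le g(x_1)\}$, and assume that the graph of $g$ is contained in $F(u)$. Then every blow-up of $u$ is a half-space solution.
\end{prop}

\begin{proof}
We first show that $g$ is concave. Otherwise, a strictly convex parabola touches the graph of $g$ locally from below at some point $x_0$. Let $B_R(y)$ be a large disc, tangent to the parabola at $x_0$ and centered above it. Near $x_0$, the complement of the disc is contained in $K(u)$. By Lemma \ref{modica}, $v\le(\psi_0)_+$ near $x_0$, where $\psi_0=R-|x-y|$. We have $E[\psi_0]=1-\psi_0/|x-y|$. Lemma \ref{touch} gives $v=(\psi_0)_+$ near $x_0$, which contradicts $E[v]=1$.

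Since $g$ is concave, $g(rs)/r$ converges as $r\to0$ to a function $g_0$ that is linear on each half-line. A blow-up $u_0$ vanishes below the graph of $g_0$, and this graph lies in $F(u_0)$. Let $e$ and $e'$ be the upward unit normals to its two halves. By Proposition \ref{half}, $v_0=x\cdot e$ in $\{x\cdot e>0\}$ and $v_0=x\cdot e'$ in $\{x\cdot e'>0\}$. Both half-planes contain a neighborhood of $e_2$. Hence $e=e'$ and $v_0=(x\cdot e)_+$.
\end{proof}

\section{Regularity of the free boundary}\label{regul}

In this section we prove Theorem \ref{reg}. For $h$ in a bounded subset of $C^2$, we have
\begin{equation}\label{expand}
E[x_n+\eps h]=1+\eps\cL_ph+O(\eps^2),\qquad \cL_ph:=x_n\big(\Delta_{x'}h+(p-1)h_{nn}\big)+p\,h_n .
\end{equation}

\begin{lem}\label{improve}
There are universal constants $r\in(0,1/4)$, $\eps_0>0$ and $C$ with the following property. Let $u$ be a solution in $B_1$ with $0\in F(u)$ and
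\begin{equation}\label{trap}
(x_n-\eps)_+\le v\le(x_n+\eps)_+\quad\text{in }B_1,\qquad 0<\eps\le\eps_0 .
\end{equation}
Then there is a unit vector $e$ with $|e-e_n|\le C\eps$ such that
$$(x\cdot e-\eps r/2)_+\le v\le(x\cdot e+\eps r/2)_+\quad\text{in }B_r.$$
\end{lem}

\begin{proof}
Let $C_0\ge1$ be the constant in Lemma \ref{linear}. We set $r=1/(46C_0)$, $C=2C_0$ and $\mu=C_0r^2$. Suppose that the conclusion fails for solutions $u_k$, with $\eps_k\to0$ and exponents $p_k\to p$.

\smallskip
{\it Step I. Linearization.} By \eqref{trap} and the $C^{1,\beta}$ estimates, $v_k\to x_n$ in $C^1_{\rm loc}(B_1^+)$. By the Schauder estimates, the convergence holds in $C^3_{\rm loc}(B_1^+)$. Let $w_k=(v_k-x_n)/\eps_k$, so that $|w_k|\le1$ in $B_1\cap\{x_n>\eps_k\}$.

Subtracting $E[x_n]=1$ from $E[v_k]=1$, we get a linear equation for $w_k$. Its coefficients converge to those of $\cL_p$ in $C^1_{\rm loc}(B_1^+)$. Thus a subsequence of $w_k$ converges in $C^2_{\rm loc}(B_1^+)$ to a function $w$ with $\cL_pw=0$ and $|w|\le1$. By Lemma \ref{linear}, there is $\ell(x)=\ell_0+\xi\cdot x'$ with $|\xi|\le C_0$ and
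$$|w-\ell|\le9\mu\quad\text{in }B_{3r}^+.$$

\smallskip
{\it Step II. Barriers near $\{x_n=0\}$.} We claim that, for large $k$,
\begin{equation}\label{claim}
\big(x_n+\eps_k(\ell-11\mu)\big)_+\le v_k\le\big(x_n+\eps_k(\ell+11\mu)\big)_+\quad\text{in }B_r.
\end{equation}
Let $M=(1+\sup_{B_1}|\ell|)/r^2$, and fix $0<\eta<r$ with $Mn\eta^2\le\mu/2$. In $\{x_n\ge\eta\}$ the claim follows from Step I. In $\{x_n\le-\eta\}$ all three terms vanish for large $k$.

Let $y\in B_r$ with $|y_n|<\eta$. In $D=\{|x'-y'|<r,\ |x_n|<\eta\}$ we consider
$$H=|x'-y'|^2-\frac{n-1}{2p_k-1}\,x_n^2-\eta x_n,\qquad \psi^\pm=x_n+\eps_k\big(\ell\pm10\mu\pm MH\big).$$
A computation gives $\cL_{p_k}H=-p_k\eta$. By \eqref{expand}, $E[\psi^+]<1<E[\psi^-]$ in $D$ for large $k$. Note also that $MH$ differs from $M|x'-y'|^2$ by at most $\mu/2$ in $D$.

We have $\psi^-\le v_k\le(\psi^+)_+$ on $\partial D$. On the lateral part this follows from \eqref{trap} and the choice of $M$. On $\{x_n=\eta\}$ it follows from Step I. On $\{x_n=-\eta\}$ we have $v_k=0>\psi^-$. How large $k$ must be does not depend on $y$. Lemma \ref{comp} now gives \eqref{claim} at $y$.

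\smallskip
{\it Step III. Conclusion.} Since $0\in F(u_k)$, \eqref{claim} forces $|\ell_0|\le11\mu$. Let $e$ be the unit vector in the direction $(\eps_k\xi,1)$. Then $|e-e_n|\le C\eps_k$ and, for large $k$,
$$(x\cdot e-23\mu\eps_k)_+\le v_k\le(x\cdot e+23\mu\eps_k)_+\quad\text{in }B_r.$$
Since $23\mu=r/2$, we have reached a contradiction.
\end{proof}

\begin{thm}\label{flat}
There are universal constants $\bar\eps,\alpha>0$ with the following property. If $u$ is a solution in $B_1$ with $0\in F(u)$ and $|v-(x_n)_+|\le\bar\eps$ in $B_1$, then $F(u)$ is a $C^{1,\alpha}$ graph near $0$.
\end{thm}

\begin{proof}
The lower bound in \eqref{growth} gives $v=0$ in $B_{1/2}\cap\{x_n\le-2n\bar\eps\}$. Hence, for each $x_0\in F(u)\cap B_{1/4}$, the rescaling of $u$ from $B_{1/4}(x_0)$ to $B_1$ satisfies \eqref{trap} with $\eps=C\bar\eps$.

Define $\alpha$ by $r^\alpha=1/2$, and iterate Lemma \ref{improve}. We obtain a unit vector $\nu(x_0)$ with $|\nu(x_0)-e_n|\le C\bar\eps$ such that, for $0<s\le1/4$,
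$$\big((x-x_0)\cdot\nu(x_0)-C\bar\eps s^{1+\alpha}\big)_+\le v\le\big((x-x_0)\cdot\nu(x_0)+C\bar\eps s^{1+\alpha}\big)_+\quad\text{in }B_s(x_0).$$
Comparing these bounds at two points shows that $\nu$ is $\alpha$-H\"older continuous. Thus $F(u)$ is a $C^{1,\alpha}$ graph in the direction $e_n$ near $0$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{reg}]
{\bf Case (a).} We may take $r=1$. If no $\delta_0$ works, there are counterexamples $u_j$ that vanish in $B_1\cap\{x_n\le-j^{-2}\}$. By Lemma \ref{cpt}, a subsequence of $(u_j)_{1/j}$ converges to an entire solution $u$ with $0\in F(u)$ and $u=0$ in $\{x_n\le0\}$. Proposition \ref{half} gives $v=(x_n)_+$. So Theorem \ref{flat} applies to $(u_j)_{1/j}$ for large $j$, a contradiction.

{\bf Case (b).} By Lemma \ref{cpt}, any blow-up of $u$ satisfies the assumptions of Proposition \ref{plane}. Hence some blow-up of $u$ is a half-space solution, and Theorem \ref{flat} applies to a rotation of some $u_r$.

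{\bf Case (c).} If no $\kappa$ works, there are counterexamples $u_j$ with $p_j\to2$ and $r_j\to0$. A subsequence of $(u_j)_{r_j}$ converges to an entire solution $u$ with $p=2$. It has quadratic growth, $0\in F(u)$, and $|K(u)\cap B_1|\ge\delta|B_1|$.

By \cite{C1,C2}, such entire solutions are convex, and their blow-ups at points of positive density are half-space solutions. Here $K(u)$ is convex with nonempty interior, so it has positive density at $0$. Hence $|v_s-(x\cdot e)_+|\le\bar\eps/2$ in $B_1$ for some $s>0$ and some unit vector $e$. Theorem \ref{flat} applies to $(u_j)_{sr_j}$ for large $j$, a contradiction.
\end{proof}

\section{Homogeneous solutions with axial symmetry}\label{ode}

In this section and the next one we assume $n\ge4$ and $1<p<2$, so that $q>2$. Constants depend on $n$ and $p$.

Let $\theta\in[0,\pi]$ be the angle between $x$ and $e_n$, and let $u=|x|^q\vp(\theta)$. We define
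$$G(s,t)=(q^2s^2+t^2)^{1/2},\qquad a(s,t)=qs\,G^{p-2},\qquad b(s,t)=t\,G^{p-2}.$$
Then $|\nabla u|^{p-2}\nabla u=|x|(a\,e_r+b\,e_\theta)$, where $a$ and $b$ are evaluated at $(\vp,\vp')$. With $\sigma(\theta)=\sin^{n-2}\theta$, the equation $\Delta_pu=1$ becomes
\begin{equation}\label{eq}
\Phi'=\sigma\,\big(1-n\,a(\vp,\vp')\big),\qquad\Phi:=\sigma\,b(\vp,\vp').
\end{equation}
We call $\Phi$ the \emph{flux}. The equation is invariant under $\theta\mapsto\pi-\theta$, which reverses the sign of the flux. For $s\ge0$ and $(s,t)\ne0$, we have
\begin{equation}\label{ab}
0\le a\le(qs)^{p-1},\qquad |b|^{q-1}\le|t|\le C(|b|^{q-1}+s),
\end{equation}
\begin{equation}\label{dab}
|\nabla a|+|\nabla b|\le CG^{p-2},\qquad \partial_tb\ge(p-1)G^{p-2}.
\end{equation}
In particular, \eqref{eq} is a regular second order equation in $(0,\pi)$ as long as $(\vp,\vp')\neq0$.

We will use two explicit solutions. The \emph{radial solution} is the constant $A_{\rm rad}=n^{1-q}/q$. The \emph{cylindrical solution} and its flux are
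$$\vp_0=c_0\sin^q\theta,\qquad c_0=\frac{(n-1)^{1-q}}q>A_{\rm rad},\qquad\Phi_0=\frac{\sin^{n-1}\theta\,\cos\theta}{n-1}.$$

\begin{lem}\label{upper}
Let $\vp$ be a positive solution to \eqref{eq} in $[\theta_1,\theta_2]\subset[0,\pi/2]$ with $\Phi(\theta_1)\le\theta_1^{n-1}$. Then
$$\vp(\theta)\le C\big(\vp(\theta_1)+\theta^q\big),\qquad\vp'(\theta)\le C\big(\vp(\theta)+\theta^{q-1}\big)\quad\text{in }[\theta_1,\theta_2].$$
\end{lem}

\begin{proof}
Since $\Phi'\le\sigma$, we have $\Phi\le C\theta^{n-1}$ and $b\le C\theta$. The second estimate follows from \eqref{ab}, and the first from Gronwall's lemma.
\end{proof}

\begin{lem}\label{unique}
Let $\vp$ solve \eqref{eq} in $(0,\theta_1)$, with $0<\vp\le M\theta^q$ for some $M$. Then $\vp=\vp_0$.
\end{lem}

\begin{proof}
Here constants may depend on $M$. By \eqref{ab}, $a\to0$ as $\theta\to0$, so $\Phi$ has a finite limit at $0$. If this limit were not zero, then $|\vp'|\ge|b|^{q-1}\to\infty$, which is incompatible with $0<\vp\le M\theta^q$. Therefore
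$$\Phi(\theta)=\int_0^\theta\sigma(1-na).$$
For small $\theta$, it follows that $b$ is comparable to $\theta$. By \eqref{ab}, $\vp'$ is comparable to $\theta^{q-1}$. The same holds for $\vp_0$.

Let $w=\vp-\vp_0$ and $m(\theta)=\sup_{0<s\le\theta}s^{1-q}|w'(s)|$. Then $m<\infty$ and $|w|\le m\theta^q$. Denote by $a_0,b_0$ the values of $a,b$ at $(\vp_0,\vp_0')$. On the segment joining $(\vp,\vp')$ and $(\vp_0,\vp_0')$, the quantity $G^{p-2}$ is comparable to $\theta^{2-q}$. By \eqref{dab} and the formula for $\Phi$, we obtain in turn
$$|a-a_0|\le Cm\theta,\qquad|b-b_0|\le Cm\theta^2,\qquad|w'|\le C\big(\theta^{q-2}|b-b_0|+|w|\big)\le Cm\theta^q .$$
Thus $m(\theta)\le C\theta\,m(\theta)$. So $w=0$ near $0$, and hence in $(0,\theta_1)$.
\end{proof}

We next count the zeros of solutions to the linearized equation. This is where the restrictions on $p$ and $n$ appear.

\begin{lem}\label{sturm}
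Let $\omega\not\equiv0$ solve the linearization of \eqref{eq} at $\vp_0$ in $(0,\pi)$.
\begin{itemize}
\item[(i)] If $\omega'(\pi/2)=0$, then $\omega$ has at least two zeros in $(\pi/2,\pi)$.
\item[(ii)] If $q>3$ and $n\ge5$, then $\omega$ has at least four zeros in $(0,\pi)$. The same is true if $q>3$, $n=4$, and $\omega$ does not tend to $0$ as $\theta\to0$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\rho=|x'|$. The function $z=|x|^q\omega(\theta)$ solves the linearization of $\Delta_pu=1$ at $c_0\rho^q$, that is,
$$(p-1)\Big(z_{\rho\rho}+\frac{n-q}{\rho}z_\rho\Big)+z_{nn}=0 .$$
We write $\rho=\sqrt{p-1}\,R\sin\tau$, $x_n=R\cos\tau$ and $z=R^qZ(\tau)$. The map $\theta\mapsto\tau$ is an increasing diffeomorphism of $(0,\pi)$ that commutes with the reflection about $\pi/2$. We get
$$Z''+(n-q)\cot\tau\,Z'+qn\,Z=0.$$
Let $\nu=(n-q)/2$, $\lambda=\max\{\nu,1-\nu\}\ge1/2$ and $y=Z\sin^\nu\tau$. Then
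$$y''+\Big(\kappa_*^2-\frac{\lambda(\lambda-1)}{\sin^2\tau}\Big)y=0,\qquad\kappa_*=\frac{n+q}2 .$$
Let $C_j^{(\lambda)}$ be the Gegenbauer polynomial of degree $j$. The function
$$y_j=\sin^\lambda\tau\;C_j^{(\lambda)}(\cos\tau)$$
solves the same equation with $j+\lambda$ in place of $\kappa_*$, and it has exactly $j$ zeros in $(0,\pi)$ \cite[\S\S3.3, 4.7]{Sz}. Observe that
$$j+\lambda<\kappa_*\quad\Longleftrightarrow\quad j<\min\{q,n-1\}.$$

We claim that, under this condition, $y$ vanishes in each of the $j+1$ nodal intervals of $y_j$. For the interior intervals this is Sturm's theorem. Consider the first one, $(0,\tau_1)$, and suppose, after changing signs, that $y>0$ and $y_j>0$ there. The Wronskian $W=y_j'y-y_jy'$ is strictly increasing there, and $W(\tau_1)\le0$. So $W\le-c<0$ near $0$, and $(y/y_j)'\ge c/y_j^2$. Since $\lambda\ge1/2$, this gives $y/y_j\to-\infty$ as $\tau\to0$, a contradiction. The last interval is treated in the same way.

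For (i) we take $j=2$. Now $y$ is even about $\pi/2$ and $y(\pi/2)\neq0$. Hence it vanishes in the right half of the middle interval, and again in the last interval.

For (ii) with $n\ge5$ we take $j=3$. If $n=4$ and $q>3$, then $\kappa_*=3+\lambda$, and $y_3\sin^{-\nu}\tau=O(\tau^{q-3})$ tends to $0$. So $y$ is not a multiple of $y_3$, and $W$ is a nonzero constant. The argument for the end intervals still applies, and Sturm's separation theorem covers the interior ones.
\end{proof}

\section{Singular free boundaries}\label{sing}

In this section we prove Theorems \ref{double} and \ref{single}. We keep the assumptions and notation of Section \ref{ode}.

Fix $\theta_*\in\{0,\pi/2\}$ and let $A_*=\vp_0(\theta_*)$. For $A>A_*$, let $\vp_A$ be the solution to \eqref{eq} with
$$\vp_A(\theta_*)=A,\qquad\vp_A'(\theta_*)=0,$$
and let $\Phi_A$ be its flux. If $\theta_*=0$, we mean the $C^1$ solution of
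$$b(\vp,\vp')=\frac1\sigma\int_0^\theta\sigma\,\big(1-na(\vp,\vp')\big).$$
Since $b$ is smoothly invertible in $t$ near $(A,0)$, the contraction principle in $C^1[0,\theta_1]$ gives a unique local solution. It depends continuously on $A$.

While $\vp_A>0$, \eqref{ab} shows that $1+\vp_A+|\Phi_A|^{q-1}$ has bounded logarithmic derivative on compact subsets of $(0,\pi)$. Hence $\vp_A$ extends to a maximal interval of positivity $[\theta_*,T(A))$, with $T(A)\le\pi$. If $T(A)<\pi$, then $\vp_A\to0$ at $T(A)$. In that case $\Phi_A$, and therefore $\vp_A'$, has a finite limit there.

\begin{defn}
We say that $A$ is \emph{critical} if $T(A)<\pi$ and $\vp_A'(\theta)\to0$ as $\theta\to T(A)$. An \emph{upward crossing} of $\vp_A$ is a point of $(\theta_*,T(A))$ where $\vp_A=\vp_0$ and $\vp_A'>\vp_0'$. We denote by $N(A)$ the number of upward crossings.
\end{defn}

Since $\vp_A\not\equiv\vp_0$, all the zeros of $w_A:=\vp_A-\vp_0$ in $(\theta_*,T(A))$ are simple. At an upward crossing we have $\Phi_A>\Phi_0$, by \eqref{dab}.

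\begin{lem}\label{const}
If $A>A_*$ is not critical, then $N$ is finite and constant near $A$.
\end{lem}

\begin{proof}
Suppose that $T(A)<\pi$. Then $\vp_A'(T(A))<0$, and the equation is regular at that point. Nearby solutions vanish at nearby points, where $\vp_0>0$. The conclusion follows from continuous dependence, because the zeros of $w_A$ are simple and $w_A(\theta_*)>0$.

Suppose that $T(A)=\pi$. For the same reasons, it is enough to exclude a sequence $A_j\to A$ such that $\vp_{A_j}$ has an upward crossing at a point $\pi-t_j$, with $t_j\to0$.

Given such a sequence, let $\tilde\vp_j(t)=\vp_{A_j}(\pi-t)$. This is a positive solution in $[t_j,\pi/2]$, with $\tilde\vp_j(t_j)=\vp_0(t_j)$. Its flux at $t_j$ equals
$$-\Phi_{A_j}(\pi-t_j)<-\Phi_0(\pi-t_j)\le t_j^{n-1}.$$
Lemma \ref{upper} gives $\tilde\vp_j(t)\le Ct^q$ in $[t_j,\pi/2]$. In the limit, $0<\vp_A(\pi-t)\le Ct^q$ in $(0,\pi/2]$. By Lemma \ref{unique}, $\vp_A=\vp_0$, a contradiction.
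\end{proof}

\begin{lem}\label{near}
There are values of $A>A_*$, arbitrarily close to $A_*$, such that:
\begin{itemize}
\item[(i)] $N(A)\ge1$, if $\theta_*=\pi/2$;
\item[(ii)] $N(A)\ge2$, if $\theta_*=0$ and $n,p$ are as in Theorem \ref{single}.
\end{itemize}
\end{lem}

\begin{proof}
{\it Step I. Convergence.} We show that, as $A\to A_*$, we have $T(A)\to\pi$ and $\vp_A\to\vp_0$ in $C^1_{\rm loc}(\theta_*,\pi)$. This is clear if $\theta_*=\pi/2$.

Let $\theta_*=0$. By Lemma \ref{upper} and \eqref{ab}, there is $\theta_1>0$ such that, for small $A$, we have $na\le1/2$ in $[0,\theta_1]$ as long as $\vp_A>0$. There $b\ge c\theta$, so $\vp_A$ is increasing and stays positive. Thus
\begin{equation}\label{two}
A+c\theta^q\le\vp_A\le C(A+\theta^q),\qquad c\theta^{q-1}\le\vp_A'\le C(A+\theta^{q-1})\quad\text{in }[0,\theta_1].
\end{equation}
By Lemma \ref{unique}, every subsequential limit in $(0,\theta_1)$ is $\vp_0$. Continuous dependence extends the convergence to $(0,\pi)$.

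\smallskip
{\it Step II. Linearization.} The function $w_A$ solves a linear equation. Its coefficients converge locally uniformly to those of the linearization at $\vp_0$. We divide $w_A$ by $|w_A(\pi/2)|+|w_A'(\pi/2)|$. Along a subsequence, the quotients converge in $C^1_{\rm loc}(\theta_*,\pi)$ to a solution $\omega\not\equiv0$ of the linearized equation. If $\theta_*=\pi/2$, then $\omega'(\pi/2)=0$.

The zeros of $\omega$ are simple, so they persist for $w_A$. The sign of $\omega'$ alternates at consecutive zeros. Hence Lemma \ref{sturm} gives (i), and also (ii) when $n\ge5$.

\smallskip
{\it Step III. The case $n=4$, $3<q<5$, $\theta_*=0$.} Let $m(\theta)=(A+\theta^{q-1})^{p-2}$. For $0\le s\le1$, the value of $G$ at $s(\vp_A,\vp_A')+(1-s)(\vp_0,\vp_0')$ lies between $cs(A+\theta^{q-1})$ and $C(A+\theta^{q-1})$, by \eqref{two}. We integrate \eqref{dab} along this segment, using $p>1$. With $a_0,b_0$ as before, we find in $(0,\theta_1]$
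$$|a-a_0|\le Cm\,(|w_A|+|w_A'|),\qquad|w_A'|\le C\big(m^{-1}|b-b_0|+|w_A|\big).$$
The function $\theta^{q-2}m(\theta)=(A\theta^{1-q}+1)^{p-2}$ is increasing. Since $q<5$, it follows that $\sigma^{-1}\int_0^\theta\sigma m\le C\theta m$. As $\sigma(b-b_0)=-n\int_0^\theta\sigma(a-a_0)$, we obtain
$$|w_A'(\theta)|\le C|w_A(\theta)|+C\theta\sup_{[0,\theta]}\big(|w_A|+|w_A'|\big).$$
Recall that $w_A(0)=A$. Hence there is $\theta_2>0$, independent of $A$, such that $|w_A'|\le CA$ and $A/2\le w_A\le2A$ in $[0,\theta_2]$.

We repeat Step II with $w_A/A$. Now $\omega\ge1/2$ in $(0,\theta_2]$, and Lemma \ref{sturm} (ii) applies.
\end{proof}

Suppose that $A$ is critical. We set $u=|x|^q\vp_A(\theta)$ for $\theta_*\le\theta<T(A)$ and $u=0$ for $\theta\ge T(A)$. If $\theta_*=\pi/2$, we extend $u$ evenly in $x_n$. Then $u\in C^1(\R^n)$.

The continuous field $|\nabla u|^{p-2}\nabla u$ vanishes on $K(u)$. It has divergence $1$ in $\{u>0\}$ off the $x_n$-axis, and the axis is removable for bounded fields. Thus $u$ is an entire solution to \eqref{ob}, homogeneous of degree $q$. It remains to find critical values.

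\begin{proof}[\bf Proof of Theorem \ref{double}]
Take $\theta_*=\pi/2$. We claim that $N(A)=0$ for large $A$.

Suppose that $\bar\theta$ is an upward crossing. Then $\Phi_A(\bar\theta)>\Phi_0(\bar\theta)\ge-1$. Since $\Phi_A'\le1$ and $\Phi_A(\pi/2)=0$, we get $|\Phi_A|\le3$ in $[\pi/2,\bar\theta]$. By \eqref{ab}, $|\vp_A'|\le C(1+\vp_A)$ in $[\pi/2,\min\{\bar\theta,3\pi/4\}]$. So, for large $A$, both $\vp_A$ and $G(\vp_A,\vp_A')$ are comparable to $A$ in that interval.

As $\vp_A(\bar\theta)\le c_0$, this forces $\bar\theta>3\pi/4$. Moreover $a\ge cA^{p-1}$ in $[\pi/2,3\pi/4]$. Then \eqref{eq} gives $\Phi_A(3\pi/4)\le C-cA^{p-1}<-3$ for large $A$. This contradiction proves the claim.

By Lemma \ref{near} (i), $N$ is not constant in $(A_*,\infty)$. By Lemma \ref{const}, some $A$ in this interval is critical. Since $\pi/2<T(A)<\pi$, the associated solution has the required contact set, with $L=|\cot T(A)|$.
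\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{single}]
Take $\theta_*=0$. For $A=A_{\rm rad}$ the solution is constant, so $A_{\rm rad}$ is not critical. Since $0<A_{\rm rad}<c_0$, we have $N(A_{\rm rad})=1$. By Lemmas \ref{near} (ii) and \ref{const}, some $A\in(0,A_{\rm rad})$ is critical. The associated solution has contact set $\{\theta\ge T(A)\}$, with $0<T(A)<\pi$.

If $T(A)\le\pi/2$, then $u=0$ in $\{x_n\le0\}$, while $0\in F(u)$. Proposition \ref{half} then gives $v=(x_n)_+$, and so $A=u(e_n)=1/q>A_{\rm rad}$. This is impossible. Therefore $\pi/2<T(A)<\pi$, and the theorem holds with $L=|\cot T(A)|$.
\end{proof}

\section{Some consequences}\label{conseq}

In this section we draw some conclusions from the previous results. We call a point of $F(u)$ \emph{regular} if $F(u)$ is a $C^{1,\alpha}$ graph near it.

\begin{cor}
Let $1<p<\infty$ and let $u$ be a solution. Every point of $F(u)$ at which $\{u>0\}$ has a normal in the measure theoretic sense is regular. The regular points form a relatively open and dense subset of $\Omega\cap\partial(\operatorname{int}K(u))$.
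\end{cor}

\begin{proof}
At a point with such a normal, every blow-up vanishes in a half-space. So Proposition \ref{half} and Theorem \ref{flat} apply.

Openness is clear. For density, let $y\in\operatorname{int}K(u)$ be close to a given point of $\Omega\cap\partial(\operatorname{int}K(u))$. The largest ball centered at $y$ and contained in $K(u)$ touches $F(u)$ at a nearby point. That point is regular by Theorem \ref{reg} (a).
\end{proof}

\begin{cor}
Let $n\ge4$ and $1<p<2$. There is an entire solution whose free boundary contains an $(n-4)$-dimensional subspace of non-regular points, at each of which both $K(u)$ and $\{u>0\}$ have positive density. If $5/4<p<3/2$, the contact set can be taken convex.
\end{cor}

\begin{proof}
Extend the solutions in $\R^4$ given by Theorems \ref{double} and \ref{single} so that they are independent of the remaining variables.
\end{proof}

\begin{rem}
By Theorem \ref{reg} (c), the constant $L$ in Theorem \ref{double} must tend to $\infty$ as $p\uparrow2$. The contact cones thus collapse as one approaches the classical obstacle problem.
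\end{rem}

\begin{rem}\label{open}
We do not know whether positive density implies regularity when $p>2$, or when $p<2$ and $n\le3$. For $n\ge3$ and $p\neq2$, we do not know whether all Lipschitz free boundaries are $C^{1,\alpha}$ outside the range of Theorem \ref{single}.
\end{rem}

\appendix
\section{An estimate for the linearized problem}\label{app}

In this appendix we prove the estimate used in Lemma \ref{improve}. Results of this kind can be found in \cite{DS}. No boundary condition is needed on $\{x_n=0\}$.

\begin{lem}\label{linear}
There is a universal constant $C_0\ge1$ with the following property. If $w$ is smooth in $B_1^+$, with $\cL_pw=0$ and $|w|\le1$, then there are $\ell_0\in\R$ and $\xi\in\R^{n-1}$ such that $|\xi|\le C_0$ and
$$|w(x)-\ell_0-\xi\cdot x'|\le C_0|x|^2\quad\text{in }B_{1/2}^+.$$
\end{lem}

\begin{proof}
Let $P=x_n^{-1}\cL_p$. The function $x_n^{1-q}$ is a positive solution of $Pz=0$ that blows up on $\{x_n=0\}$. By subtracting small multiples of it, we see that a bounded subsolution in $B_R^+$ is controlled by its values on $\partial B_R\cap\{x_n>0\}$.

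We first bound the derivatives in $x'$. After mollifying in $x'$, we may assume that they are all bounded in $B_{7/8}^+$. The estimates below do not depend on the mollification.

Let $\zeta=R^2-|x|^2$, with $3/4\le R<7/8$. Then $P(\zeta^2)$ is bounded, because $\zeta_n/x_n=-2$. For $i<n$ and a large universal $M$,
$$P(\zeta^2w_i^2+Mw^2)\ge c\,\zeta^2|\nabla w_i|^2-C\zeta|w_i||\nabla w_i|-Cw_i^2+2Mw_i^2\ge0.$$
Hence $\zeta|w_i|\le C$ in $B_R^+$. Repeating the argument with $w_i$ in place of $w$, we get $|\nabla_{x'}w|+|D^2_{x'}w|\le C$ in $B_{3/4}^+$.

The equation can be written as $(p-1)(x_n^qw_n)_n=-x_n^q\Delta_{x'}w$. So $x_n^qw_n$ has a limit as $x_n\to0$. This limit is zero, because $w$ is bounded and $q>1$. Therefore $|w_n|\le Cx_n$ in $B_{1/2}^+$. It follows that $w(x)=w(x',0^+)+O(x_n^2)$, where $w(\cdot,0^+)$ has a universal $C^{1,1}$ bound. The lemma follows.
\end{proof}

\end{document}
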